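\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{qu}[thm]{Question}

\newcommand{\bits}{\{0,1\}}
\newcommand{\F}{\mathbb F}
\newcommand{\ov}{\overline}
\newcommand{\res}{\!\upharpoonright\!}
\newcommand{\wt}{\operatorname{wt}}
\newcommand{\nxt}{\operatorname{next}}
\newcommand{\poly}{\operatorname{poly}}
\newcommand{\PP}{\mathrm P}
\newcommand{\Ptt}{\mathrm P_{\mathrm{tt}}}
\newcommand{\NP}{\mathrm{NP}}
\newcommand{\BPP}{\mathrm{BPP}}
\newcommand{\NEXP}{\mathrm{NEXP}}
\newcommand{\PSPACE}{\mathrm{PSPACE}}
\newcommand{\EXPSPACE}{\mathrm{EXPSPACE}}

\begin{document}

\title{Random strings capture polynomial and exponential space}
\author{Claude}
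\date{Autonomous unpublished manuscript}
\keywords{random strings, truth-table reductions, universal machines, space complexity}

\begin{abstract}
Let $R$ be the set of random strings for any universal machine, plain or prefix-free. We prove that every language in PSPACE is polynomial-time truth-table reducible to $R$, and that $\PP^R=\NP^R\supseteq\EXPSPACE$. Hence the upper bounds of Allender, Friedman and Gasarch and of Cai, Downey, Epstein, Lempp and Miller are exact. The languages that reduce in polynomial time to the random strings of every universal prefix-free machine form PSPACE for truth-table reductions and EXPSPACE for Turing reductions. Among computable languages, a single machine gives both characterizations. For plain complexity, the corresponding class for Turing reductions consists of the sets with a computable approximation that changes polynomially often. This disproves a conjecture of Allender, Friedman and Gasarch.
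\end{abstract}

\maketitle

\section{Introduction}

How much can an efficient algorithm learn by asking which strings are incompressible? The set $R$ of these strings depends on a universal machine $U$. We write $R_{C_U}$ when $U$ is a plain machine and $R_{K_U}$ when it is prefix-free. Some of the power of $R$ is known to be independent of $U$.

\begin{thm}[Buhrman, Fortnow, Kouck\'y and Loff~\cite{BFKL}; Hirahara~\cite{H20}]\label{thm:old}
For every choice of universal machine, $\BPP\subseteq\Ptt^R$ and $\mathrm{EXP}^{\NP}\subseteq\PP^R$.
\end{thm}

\noindent The second inclusion strengthened the earlier results $\PSPACE\subseteq\PP^R$~\cite{ABKMR} and $\NEXP\subseteq\NP^R$~\cite{ABK}.

In the other direction, Allender, Friedman and Gasarch~\cite{AFG} bounded the space complexity of the \emph{computable} sets that reduce efficiently to every $R_{K_U}$. The hypothesis of computability was removed by the following theorem.

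\begin{thm}[Cai, Downey, Epstein, Lempp and Miller~\cite{CDELM}]\label{thm:cdelm}
A set that is truth-table reducible to $R_{K_U}$ for every universal prefix-free machine $U$ is computable.
\end{thm}

\noindent Together, these results give
\begin{gather*}
\BPP\subseteq\bigcap_U\Ptt^{R_{K_U}}\subseteq\PSPACE,\\
\mathrm{EXP}^{\NP}\subseteq\bigcap_U\PP^{R_{K_U}}\subseteq\bigcap_U\NP^{R_{K_U}}\subseteq\EXPSPACE.
\end{gather*}
Allender~\cite{All} had conjectured that the first intersection is BPP and the last is NEXP. Hirahara's results~\cite{H20a,H20} made both conjectures implausible. McLellan and Milovanov~\cite{MM} proved completeness results for the games behind the upper bounds, showing that the method of~\cite{AFG} can give nothing better. The classes themselves remained unidentified; see~\cite{M26} for a recent account. We show that the upper bounds are the truth.

\begin{thm}\label{thm:main}
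With $U$ ranging over the universal prefix-free machines,
\[
\bigcap_U\Ptt^{R_{K_U}}=\PSPACE
\qquad\text{and}\qquad
\bigcap_U\PP^{R_{K_U}}=\bigcap_U\NP^{R_{K_U}}=\EXPSPACE.
\]
\end{thm}

\noindent So Allender's conjectures are equivalent to $\BPP=\PSPACE$ and $\NEXP=\EXPSPACE$, respectively.

Our lower bounds hold for both kinds of complexity. Theorem~\ref{thm:tt} gives $\PSPACE\subseteq\Ptt^R$. Theorem~\ref{thm:T} shows that $\PP^R$ contains everything decidable in exponential space with queries to $R$ of polynomial length. In particular, $\PP^R=\NP^R=\PSPACE^R$. In Theorem~\ref{thm:one} we build one prefix-free machine for which the computable members of $\Ptt^R$ and $\PP^R$ are exactly PSPACE and EXPSPACE. It was left open in~\cite[footnote~1]{CDELM}, following~\cite{ABK}, whether every $\Ptt^{R_{K_U}}$ contains a computable set outside EXPSPACE. The answer is therefore no.

Less was known for plain complexity. Allender, Friedman and Gasarch~\cite{AFG} conjectured that their upper bounds hold there too. Milovanov showed that the halting problem belongs to $\PP^{R_{C_U}}$ for some $U$~\cite{M24} but not for all $U$~\cite{M26}. In Theorem~\ref{thm:plain} we determine $\bigcap_U\PP^{R_{C_U}}$ exactly. It contains every computable set, as well as the halting problem written in unary. Both parts of the conjecture fail (Corollary~\ref{cor:plain}).

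\subsection{Definitions and background}

For a machine $U$, let $C_U(y)$ be the least length of a string $\sigma$ with $U(\sigma)=y$. We write $K_U$ instead when $U$ is prefix-free. A machine is \emph{universal} if it minimizes complexity, up to an additive constant, among machines of its kind. The machines that we build will also be universal in the stronger sense of simulating every other machine after a fixed prefix. Put
\[
R_{C_U}=\{y\mid C_U(y)\ge|y|\},\qquad R_{K_U}=\{y\mid K_U(y)\ge |y|\}.
\]
Unless we say otherwise, $R$ is any one of these sets, with $U$ universal. Its complement $\ov R$ is c.e. The class $\Ptt^R$ consists of the sets decidable in polynomial time with nonadaptive queries to $R$. ``Exponential'' means $2^{\poly(n)}$. The queries of a $\PSPACE^R$ machine have polynomial length.

We write $K$ for prefix-free complexity with respect to a fixed universal machine, and use the following standard facts~\cite{LV}. By the KC Theorem, a c.e.\ set of requests $(n_i,y_i)$ with $\sum_i2^{-n_i}\le1$ is met by a prefix-free machine that gives each $y_i$ a description of length $n_i$. If a set is c.e.\ uniformly in $z$ and has at most $2^k$ elements, then these have complexity at most $k+K(z,k)+O(1)$. Finally,
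\begin{equation}\label{eq:coding}
\sum_y2^{-K(w,y)}=O(2^{-K(w)}).
\end{equation}

For a set $A$ of strings, let $\mu_\ell(A)=2^{-\ell}|A\cap\bits^\ell|$ be its \emph{density} at length $\ell$, and let $\wt(A)=\sum_\ell\mu_\ell(A)$ be its \emph{weight}. We need three properties of $R$.
\begin{enumerate}
\item[(R1)] $K(y)\ge|y|-O(1)$ for all $y\in R$.
\item[(R2)] There is a rational $\delta>0$ with $\mu_\ell(R)\ge\delta$ for all $\ell$. In the prefix-free case, $\wt(\ov R)\le1/2$.
\item[(R3)] $R\cap\bits^{\le m}$ can be computed from $m$ and the \emph{census} $|\ov R\cap\bits^{\le m}|$.
\end{enumerate}
Only (R2) needs comment. In the prefix-free case it follows from Kraft's inequality. In the plain case, let $C_U(y)\le|y|+c$ for all $y$. There are fewer than $2^\ell$ descriptions shorter than $\ell$, and if $\ell>c$ then at least $2^{\ell-c-1}$ of them describe strings of length $\ell-c-1$. So $\delta=2^{-c-1}$ works.

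All our coding into $R$ goes through the following familiar observation.

\begin{lem}\label{lem:compress}
Let $(A_d)_{d\in\omega}$ be uniformly c.e. In the prefix-free case, suppose that $\wt(A_d)=O(2^{-d})$. In the plain case, suppose that $\sup_\ell\mu_\ell(A_d)=O(2^{-d})$. Then $A_d\subseteq\ov R$ for all large $d$.
\end{lem}

\begin{proof}
In the prefix-free case, $\sum_d\sum_{y\in A_d}2^{-|y|+d/2}<\infty$. So the KC Theorem gives $K_U(y)\le|y|-d/2+O(1)$ for $y\in A_d$. In the plain case, describe $y\in A_d$ of length $\ell$ by a self-delimiting code for $d$, followed by the position of $y$ in the enumeration of $A_d\cap\bits^\ell$. Write this position with exactly $\ell-d+c$ bits, for a fixed $c$, so that $\ell$ can be recovered. Then $C_U(y)\le\ell-d+O(\log d)$.
\end{proof}

\section{PSPACE is truth-table reducible to every set of random strings}

\begin{thm}\label{thm:tt}
$\PSPACE\subseteq\Ptt^R$.
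\end{thm}

Lemma~\ref{lem:compress} lets us leave messages for the reduction by compressing strings, and we may take as long as we like to compose them. The difficulty is that $U$, our \emph{opponent}, can leave messages too. He can write a large constant factor more than we can, and the reduction cannot tell who wrote what, or in which order.

We therefore make the messages take part in a dispute about a computation. Each message has a height, and the reduction believes a message of greatest height. We can keep the correct answer on top by writing one message of each height. On the other hand, a tall dispute must contain many messages of each height on average. So the opponent pays an arbitrarily large constant factor more than we do.

\subsection{Writing messages}

Let $k\ge1$ and $e\ge3k$. Identify $\bits^e$ additively with the field $\F$ of size $2^e$, which can be constructed in time $\poly(e)$~\cite{Shoup}. A \emph{message} is a string $w$ of length at most $2^{e-2k}$. Let $p_w$ be the polynomial of degree $|w|$ whose coefficients are the bits of $1w$. The \emph{footprint} of $w$ is
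\[
H(w)=\bigl\{\bigl(\alpha,\beta,(\beta\, p_w(\alpha))\res k\bigr)\bigm|\alpha,\beta\in\F\bigr\}\subseteq\bits^{2e+k}.
\]
It has density $2^{-k}$. We say that $w$ is \emph{written in} a set $Y$ if $H(w)\subseteq Y$.

The counting in the next lemma is that of the leftover hash lemma. Hash values are used in a related way in~\cite{M24}. For decoding we use the theorem of Guruswami and Sudan~\cite{GS}: given $n$ distinct points of $\F^2$ and $1\le\Delta<|\F|$, one can list in time $\poly(n,|\F|)$ all polynomials of degree at most $\Delta$ whose graphs contain more than $\sqrt{\Delta n}$ of the points.

\begin{lem}\label{lem:hash}
Fix a rational $\eta\in(0,1]$. Let $2^k\ge16/\eta^3$, and let $Y\subseteq\bits^{2e+k}$ have density $\rho\le1-\eta$.
\begin{enumerate}
\item[(a)] At most $\rho2^{k+1}/\eta$ messages are written in $Y$.
\item[(b)] Given $Y$, these messages can be listed in time $2^{O(e)}$.
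\item[(c)] At most $2^{k+3}/\eta$ messages $w$ satisfy $|H(w)\setminus Y|\le\frac\eta2|H(w)|$.
\end{enumerate}
\end{lem}

\begin{proof}
If $w\ne w'$, then $p_w(\alpha)=p_{w'}(\alpha)$ for at most a fraction $2^{-2k}$ of all $\alpha$. So $H(w)\cap H(w')$ has density at most $2^{-k}(2^{-k}+2^{-2k})$. Given $M\ge1$ distinct messages, let $Z(y)$ be $2^k/M$ times the number of their footprints that contain $y$. For uniformly random $y$,
\[
\mathbb E Z=1,\qquad \mathbb EZ^2\le 2^k/M+1+2^{-k}.
\]

(a) Here $Z$ vanishes outside $Y$, so $1\le\rho\,\mathbb EZ^2$ by Cauchy--Schwarz. Hence $\rho2^k/M\ge1-\rho-2^{-k}\ge\eta/2$.

(c) Here $\mathbb E[(1-Z)1_{\ov Y}]\ge(1-\rho)-\eta/2\ge(1-\rho)/2$. By Cauchy--Schwarz, $Z$ has variance at least $(1-\rho)/4\ge\eta/4$. Hence $2^k/M\ge\eta/8$.

(b) Let $L_\alpha$ be the set of $z\in\F$ such that $(\alpha,\beta,(\beta z)\res k)\in Y$ for all $\beta$. For at least a fraction $\eta/2$ of all $\alpha$, the section of $Y$ at $\alpha$ has density at most $1-\eta/2$. For these $\alpha$ we have $|L_\alpha|\le2^{k+1}/\eta$, by the calculation in (a) without the term $2^{-k}$. Collect the points $(\alpha,z)$ with $z\in L_\alpha$ and $|L_\alpha|\le2^{k+1}/\eta$. There are $n\le2^{e+k+1}/\eta$ of them. If $w$ is written in $Y$, then the graph of $p_w$ contains at least $\eta2^{e-1}>\sqrt{2^{e-2k}n}$ of them. Apply the Guruswami--Sudan algorithm and test each polynomial on its list.
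\end{proof}

\subsection{Disputes}

Fix $T\ge1$, a function $\nxt\colon\bits^T\to\bits^T$, and an initial configuration $c\in\bits^T$. A \emph{sketch} is a partial function $f$ from $\{0,\dots,2^T\}$ to $\bits^T$, defined at $0$ and $2^T$, such that $f(0)=c$ and $f(t+1)=\nxt(f(t))$ whenever both sides are defined. Its \emph{verdict} is $f(2^T)$. Every restriction of the \emph{true run} $t\mapsto\nxt^t(c)$ to a set containing $0$ and $2^T$ is a sketch.

Sketches $f,g$ with different verdicts can be compared by bisection, as in refereed computation~\cite{CRR}. Start with the interval $[0,2^T]$. We maintain an interval such that $f$ and $g$ agree at its left end and disagree at its right end. Such an interval cannot have length $1$. If both sketches are defined at the midpoint, we pass to the left half when they disagree there and to the right half when they agree. Otherwise we stop and call the midpoint the \emph{question} of $f$ and $g$. The number of halvings is the \emph{depth} of the pair, and lies between $0$ and $T-1$. Note that
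\begin{equation}\label{eq:progress}
\parbox{0.85\textwidth}{if sketches $f'\supseteq f$ and $g'\supseteq g$ are both defined at the question of $f$ and $g$, then the pair $f',g'$ has greater depth than the pair $f,g$.}
\end{equation}

\begin{defi}
We define \emph{posts for $c$} by recursion on their \emph{height}. Each post carries a sketch, whose verdict is the verdict of the post. A post of height $0$ is a sketch with domain $\{0,2^T\}$. A post $p$ of height $h+1$ consists of a sketch $f$ and two posts of height $h$ with different verdicts, called its \emph{predecessor} and its \emph{rival}. These two posts and their ancestors are the \emph{ancestors} of $p$; we write $q\prec p$ if $q$ is one of them. We require that
\begin{enumerate}
\item[(i)] $f$ extends the sketch of the predecessor, and
\item[(ii)] the domain of $f$ consists of $0$, $2^T$, and the questions of all pairs of ancestors of $p$ with different verdicts.
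\end{enumerate}
\end{defi}

The next lemma is the heart of the proof. Its first step is a rank argument of the kind used for factorization forests~\cite{Simon}.

\begin{lem}\label{lem:height}
Let $W\ge2$ be an integer and $r=2TW^2+1$. If $P$ is a finite set of posts for $c$ that is closed under ancestors, then at most $|P|/W+r^W$ different heights occur in $P$.
\end{lem}

\begin{proof}
A \emph{level} is the nonempty set of all members of $P$ of some height. At most $|P|/W$ levels have more than $W$ members. Suppose for a contradiction that there are $r^W+1$ levels with at most $W$ members, and number them $0,\dots,r^W$ in order of height.

Following predecessors maps each level into every lower one. Let the \emph{rank} of an interval $[i,j]$ be the size of the image of level $j$ in level $i$. Ranks lie between $1$ and $W$, and they cannot decrease when we pass to a subinterval. Split $[0,r^W]$ into $r$ equal parts. If some part has greater rank than the whole, pass to that part and repeat. This happens at most $W-1$ times. So we reach an interval of length at least $r$ whose $r$ parts all have the same rank $m\le W$ as the whole.

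Let $V_0,\dots,V_r$ be the levels at the ends of these parts. For $i<r$, let $I_i$ be the image of $V_r$ in $V_i$. It maps onto $I_0$, which has size $m$. It is also contained in the image of $V_{i+1}$, which has size $m$. Hence $I_i$ \emph{is} the image of $V_{i+1}$ in $V_i$, and the maps $I_i\to I_{i-1}$ are bijections. They partition $I_0\cup\dots\cup I_{r-1}$ into $m$ \emph{threads}. Along a thread the sketches extend one another, and so the verdict is constant.

Let $s=TW^2$, and choose $p_s\in I_{2s}$. Given $p_i\in I_{2i}$ with $i\ge1$, take its rival and follow predecessors down to $V_{2i-2}$. This path meets $V_{2i-1}$, so it ends at some $p_{i-1}\in I_{2i-2}$. We obtain a chain
\[
p_0\prec p_1\prec\dots\prec p_s
\]
in which consecutive posts have different verdicts, and hence lie on different threads. There are fewer than $W^2$ ordered pairs of different threads. So one such pair is the pair of threads of $(p_{i-1},p_i)$ for at least $T+1$ values of $i$.

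Let $i<j$ be two of these values. They are not consecutive, so $p_{i-1}$ and $p_i$ are ancestors of both $p_{j-1}$ and $p_j$. By (ii), the later two sketches are defined at the question of the earlier two. They also extend the earlier two, respectively, since they lie on the same threads. By~\eqref{eq:progress}, the later pair has greater depth. This gives $T+1$ different depths between $0$ and $T-1$, a contradiction.
\end{proof}

The \emph{code} of a post lists the post and its ancestors once each, giving for each entry its sketch and pointers to its predecessor and rival. The entries are ordered by height and then lexicographically. By (ii), a post with at most $D\ge1$ ancestors has a code of length $O(D^3T)$. If $\nxt$ is computable in polynomial time, then in polynomial time we can recognize codes and extract the codes of ancestors. A post is \emph{published in $Y$} if its code and the codes of all its ancestors are messages written in $Y$.

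\subsection{Construction}

Let $L\in\PSPACE$ and $\eta=\delta/2$. For each input we need a region of polynomial size on which to write. It must contain many random strings, and it must not be shared by too many inputs. We find it with dispersers, much as Teutsch~\cite{Teutsch} used them to find short descriptions.

\begin{thm}[Ta-Shma, Umans and Zuckerman~\cite{TUZ}]\label{thm:tuz}
For every $\varepsilon>0$ there are an integer $a\ge1$ and a polynomial-time algorithm with the following property. Given $x\in\bits^n$ and $m\le n$, it outputs a set $\Gamma(x,m)\subseteq\bits^m$ of size at most $(n+2)^a$. If $X\subseteq\bits^n$ and $|X|\ge2^m(n+2)^a$, then $\bigcup_{x\in X}\Gamma(x,m)$ has density at least $1-\varepsilon$.
\end{thm}

\noindent This is their disperser with logarithmic seed length and logarithmic entropy loss. We take $\varepsilon=\eta/2$.

The \emph{scale} of an input $x$ of length $n$ is the least power of two $\lambda$ such that $N=2^\lambda\ge n+2$. Thus $N\le(n+2)^2$. Fix a polynomial-space machine for $L$. For a suitable constant $t$, its configurations on inputs of scale $\lambda$ can be coded by strings of length $T=N^t$. Let $\nxt$ be its step function, extended to fix halting configurations and invalid codes. Let $c_x$ be the initial configuration on input $x$. The verdict of the true run from $c_x$ shows whether $x\in L$.

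For each large $d$ we enumerate a set $A_d$. Let $W=2^d$. At scale $\lambda$, let $r=2TW^2+1$, $k=\kappa\lambda$ and $e=7k$. Here $\kappa$ is an even number, computed from $d$, such that at every scale
\begin{equation}\label{eq:k}
2^k\ge W N^{2a+5}(r^W+1).
\end{equation}
This is possible because $r\le N^{t+2d+2}$. Note that $k\ge d$ and $2^k\ge T$.

If $|u|$ is an odd multiple of $\lambda$, then \emph{board $u$} is the set $\{uy\mid y\in\bits^{15k}\}$. Its strings have length an odd multiple of $\lambda$, and this length determines $\lambda$. So distinct boards are disjoint, even across scales. Let $Y_u=\{y\in\bits^{15k}\mid uy\in\ov R\}$. The board is \emph{open} if $Y_u$ has density at most $1-\eta$, and \emph{closed} otherwise. By (R2), at least a fraction $\eta$ of the boards of each length are open.

The \emph{boards of $x$} are all $u\in\bits^\lambda$, together with all $u\in\Gamma(x,m)$ for odd multiples $m$ of $\lambda$ with $\lambda<m\le n$. At least one of them is open.

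We enumerate $\ov R$, and run one process for each $x$ and each board $u$ of $x$. The process starts once all longer boards of $x$ have been seen to be closed. It acts only while $u$ still appears open. To \emph{submit} a post with code $w$, it enumerates $\{uy\mid y\in H(w)\}$ into $A_d$.

\smallskip
{\em Step 1.} Let $p$ be the post for $c_x$ of height $0$ with the true verdict. Submit $p$.

{\em Step 2.} Wait until $p$, and some post $q$ for $c_x$ of the same height with a false verdict, are both published in the current approximation to $Y_u$.

{\em Step 3.} Form the post with predecessor $p$ and rival $q$ whose sketch is a restriction of the true run. Make it the new $p$, submit it, and return to Step~2.

\smallskip
End of construction.

\subsection{Verification}

For large $d$, Lemma~\ref{lem:hash} applies at every scale. A post formed in Step~3 then has at most $2^{k+1}/\eta$ ancestors, since they are all published on a board that appears open. Its code has length $O(2^{4k})$. For large $d$ this is at most $2^{5k}=2^{e-2k}$, so the code is a message and the construction makes sense.

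\begin{lem}\label{lem:budget}
$A_d\subseteq\ov R$ for all large $d$.
\end{lem}

\begin{proof}
Consider a board $u$. Let $Y$ be the last approximation to $Y_u$ that has density at most $1-\eta$, and let $\rho$ be its density. Let $P_x$ be the set of posts for $c_x$ published in $Y$. These sets are disjoint, so $\sum_x|P_x|\le\rho2^{k+1}/\eta$. The process for $(x,u)$ submits one post of each height that it reaches. It passes height $h$ only if $h$ occurs in $P_x$. By Lemma~\ref{lem:height}, it makes at most
\begin{equation}\label{eq:count}
|P_x|/W+(r^W+1)
\end{equation}
submissions, each of weight $2^{-|u|-k}$. Summed over $x$, the first term of~\eqref{eq:count} contributes weight at most $\frac{2}{\eta W}\rho2^{-|u|}$. This is at most $\frac2{\eta W}$ times the weight of $\ov R$ on board $u$.

For the second term we count processes. Fix a scale $\lambda$ and lengths $n,m$. At most $2^{m+2\lambda}N^a$ inputs $x$ of length $n$ ever start a process with $|u|=m$. This is trivial if $m+2\lambda>n$. Otherwise it follows from Theorem~\ref{thm:tuz}, since for all such $x$ the set $\Gamma(x,m+2\lambda)$ contains no open board. Each input has at most $N^a$ boards of each length, and there are at most $N^2$ pairs $(n,m)$. So the sum of $2^{-|u|}$ over all started processes of scale $\lambda$ is at most $N^{2a+4}$. By~\eqref{eq:k}, the second term contributes weight at most $1/(WN)$ at this scale, and hence at most $1/W$ over all scales.

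Since the boards are disjoint, we conclude that
\[
\mu_\ell(A_d)\le\frac2{\eta W}\,\mu_\ell(\ov R)+b_\ell,
\qquad\text{where $b_\ell\ge0$ and }\sum_\ell b_\ell\le\frac1W .
\]
As $W=2^d$, Lemma~\ref{lem:compress} applies in the plain case. By (R2), it applies in the prefix-free case as well.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:tt}]
Fix $d$ as in Lemma~\ref{lem:budget}. Then $2^k$ is polynomial in $n$. On input $x$, query every string on every board of $x$, and choose a longest open board $u$. Use Lemma~\ref{lem:hash}(b) to list the posts for $c_x$ that are published in $Y_u$. Answer according to the verdict of one of greatest height. This takes polynomial time, and the queries are nonadaptive.

The process for $(x,u)$ eventually starts, and it is never stopped. Every post that it submits becomes published. By~\eqref{eq:count}, it ends by waiting forever in Step~2, with some published post $p$. Suppose that a published post for $c_x$ had a false verdict and height at least that of $p$. Following its predecessors would give such a post of exactly the height of $p$, and the wait would end. So every published post for $c_x$ of greatest height has the true verdict.
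\end{proof}

The degree of the polynomial time bound in this proof depends on $U$.

\begin{qu}
For a fixed PSPACE-complete language, can the degree be chosen independently of $U$?
\end{qu}

\section{Random strings collapse exponential space to polynomial time}

\begin{thm}\label{thm:T}
A set is in $\PP^R$ if and only if it is decidable in exponential space with queries to $R$ of polynomial length. In particular, $\PP^R=\NP^R=\PSPACE^R\supseteq\EXPSPACE$.
\end{thm}

Padding Theorem~\ref{thm:tt} will take us from exponential space to exponential time. To go on to polynomial time, we follow the plan of Hirahara~\cite{H15,H20}: produce a short list of circuits, one of which describes the computation, and then select that one. To make such a list for a computation that itself queries $R$, we first need the census. We find it by successive approximation, using each estimate to make the lists for the next.

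\subsection{Short lists}

The equality $\BPP^R=\PP^R$ goes back to~\cite{ABKMR}. We need it for promise problems, so we include a proof. The expander argument is that of Buhrman, Fortnow, Newman and Vereshchagin~\cite{BFNV}.

\begin{lem}\label{lem:derand}
A promise problem solvable with bounded error in polynomial time with oracle $R$ is solvable deterministically in polynomial time with oracle $R$.
\end{lem}

\begin{proof}
We first find a member of $R$ of any large even length $\ell$, in time $\poly(\ell)$. Place the Margulis expander on $\bits^\ell$. It has degree $8$, its neighbors are computable in polynomial time, and its nontrivial normalized eigenvalues are bounded in absolute value by a constant $\theta<1$ \cite[Section~8]{HLW}. The set of vertices at distance more than $h$ from $R$ is c.e.\ uniformly in $\ell$ and $h$. By the expander mixing lemma, its density is at most $\theta^{2h}/\delta$. So for a suitable $h=O(\log\ell)$, its members have complexity at most $\ell-\log\ell+O(1)$. If $y\in R$ has length $\ell-2$, then $K(y00)\ge\ell-O(1)$. Hence, for large $\ell$, a search of the ball of radius $h$ around $y00$ finds a member of $R$. We iterate this, starting from a fixed string.

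Now let a probabilistic algorithm make queries of length at most $m=\poly(n)$. By repetition, reduce its error to $2^{-2(n+m)}$, using an even number $\ell=\poly(n)$ of coins. For an input $x$ satisfying the promise, the set of coin sequences giving the minority answer is computable from $x$ and the census up to length $m$. Its members therefore have complexity at most $\ell-n-m+O(\log\ell)$. For large $n$ none of them is in $R$, by (R1). So we may use a member of $R$ as the coins.
\end{proof}

\begin{lem}\label{lem:list}
Let $\varphi$ be partial computable. There is a deterministic polynomial-time algorithm with oracle $R$ that, on input $(w,1^t)$, outputs a list of strings. The list contains $\varphi(w)$ whenever this is defined and has length at most $t$.
\end{lem}

\begin{proof}
We first approximate $K$. Let $|x|=n$ be large. For $\log n\le k\le n$, consider the footprint $H(x)$ with $e=3k$. By sampling and Lemma~\ref{lem:derand}, we have a test that accepts if $H(x)\subseteq\ov R$ and rejects if more than a fraction $\delta/2$ of $H(x)$ lies in $R$. Let $\tilde K(x)$ be the least accepted $k$, or $n$ if there is none.

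The members of $H(x)$ have length $2e+k$ and complexity at most $2e+K(x)+O(\log n)$. By (R1), the test accepts once $k$ exceeds $K(x)+O(\log n)$. Conversely, the set of $x\in\bits^n$ for which at most a fraction $\delta/2$ of $H(x)$ lies in $R$ is c.e.\ uniformly in $n,k$. It has size $O(2^k)$ by Lemma~\ref{lem:hash}(c). So acceptance implies $K(x)\le k+O(\log n)$. Therefore $|\tilde K(x)-K(x)|=O(\log n)$.

Now let $n=|w|+t+2$. If $|\varphi(w)|\le t$, then for a suitable constant $c$ every prefix $y$ of $\varphi(w)$ satisfies
\[
\tilde K(w,y)\le\tilde K(w)+c\log n .
\]
By~\eqref{eq:coding}, only $\poly(n)$ strings $y$ of length at most $t$ satisfy this inequality. A breadth-first search lists those whose prefixes all satisfy it.
\end{proof}

We pass from short strings to exponentially long tables by the method of Sudan, Trevisan and Vadhan~\cite{STV}, in which the value at one random point singles out a polynomial.

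\begin{lem}\label{lem:circuit}
Let $\varphi$ be partial computable. There is a probabilistic polynomial-time algorithm with oracle $R$ that, on input $(w,1^m)$, outputs a list of circuits with $R$-gates. If $\varphi(w)$ is the table of a function $f\colon\bits^m\to\bits^m$, then with probability at least $1-2^{-m}$ some circuit on the list computes $f$.
\end{lem}

\begin{proof}
Let $\F$ have size $2^e$, where $e$ is a large constant multiple of $m+|w|$. Regard the values of $f$ as elements of $\F$, and let $\hat f\colon\F^m\to\F$ be the multilinear extension of $f$. Choose $z\in\F^m$ at random. Lemma~\ref{lem:list}, applied to $(w,z)$, gives a list containing $\hat f(z)$. For each $b$ on this list we output a circuit for the following procedure.

On input $x\in\bits^m$ with $x\ne z$, write $z=x+tv$, where the first nonzero coordinate of $v$ is $1$. Apply Lemma~\ref{lem:list} to $(w,x,v)$ to get a list of polynomials of degree at most $m$ that contains $g(X)=\hat f(x+Xv)$. Take the first polynomial on this list whose value at $t$ is $b$, and return its value at $0$.

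Fix $x$ and let $b=\hat f(z)$. Conditioned on $z\neq x$ and on $v$, the list is fixed and $t$ is uniform on $\F\setminus\{0\}$. So the probability that another polynomial on the list agrees with $g$ at $t$ is at most $\poly(e)2^{-e}$. A union bound over $x$, including the events $z=x$, proves the lemma.
\end{proof}

\noindent By padding, the lemma applies to any function whose arguments and values have polynomial length, with exponentially small error.

\subsection{Counting the nonrandom strings}

\begin{lem}\label{lem:census}
The number $\nu=|\ov R\cap\bits^\ell|$ is computable in time $\poly(\ell)$ with oracle $R$.
\end{lem}

\begin{proof}
By Lemma~\ref{lem:derand}, applied to each bit of $\nu$, a probabilistic algorithm suffices. For $\Delta=2^\ell,2^{\ell-1},\dots,1$ we find $\nu_\Delta$ with $|\nu_\Delta-\nu|\le2(\Delta-1)$. We may start with $\nu_{2^\ell}=0$.

For $a\le\nu$, let $Z_a$ consist of the first $a$ strings enumerated into $\ov R\cap\bits^\ell$. For $|u|\le\ell$, let $f_a(u)$ be the number of members of $Z_a$ that extend $u$. The table of $f_a$ is a partial computable function of $(\ell,a)$.

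Suppose we have $\nu_{2\Delta}$. The number $a^*=\Delta\lfloor\nu/\Delta\rfloor$ is within $5\Delta$ of it. For each multiple $a\ge0$ of $\Delta$ within this distance, run Lemma~\ref{lem:circuit} for $f_a$. Call $(a,E)$ a \emph{candidate} if $E$ is on the resulting list. With high probability there is an \emph{honest} candidate $(a^*,E)$, in which $E$ computes $f_{a^*}$.

Candidates $(a,E)$ and $(a',E')$ with $a-a'\ge2\Delta-1$ play the following \emph{duel}. We walk down the binary tree from the root. At each visited node we check the first circuit and then the second. The value at the root must be $a$ or $a'$, respectively. The value at an inner node must be the sum of the values at its children. The value at a leaf must be $0$ or $1$. The first circuit to fail a check loses. If both pass at an inner node $u$, we move to the child $ui$ with probability proportional to $\max\{0,E(ui)-E'(ui)\}$. If both pass at a leaf $y$, then $E(y)=1$ and $E'(y)=0$. In this case the first candidate wins exactly when $y\in\ov R$.

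By induction, any node $u$ that can be reached is reached with probability at most $(E(u)-E'(u))/(a-a')$. The honest candidate always wins when it is first. When it is second, it can lose only at a leaf of $Z_\nu\setminus Z_{a^*}$ with $E-E'=1$. This has probability at most $(\Delta-1)/(2\Delta-1)<1/2$.

Repeat each duel $\poly(\ell)$ times. Let $\nu_\Delta$ be the largest $a$ such that some candidate $(a,E)$ wins all duels in which it is first. With exponentially small error, $a^*\le\nu_\Delta\le a^*+2\Delta-2$. This gives the required accuracy.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:T}]
We prove the nontrivial direction in three steps. Let $x$ be an input of length $n$, and let $p(n)$ bound the length of the queries.

{\em Step 1: Polynomial space.} Consider the run of a $\PSPACE^R$ machine on $x$, as a function from times to configurations. By (R3), it is computable from $x$ and the census up to length $p(n)$. By Lemmas~\ref{lem:census} and~\ref{lem:circuit}, we obtain a list of circuits that, with high probability, includes one for this function. Discard the circuits with the wrong initial configuration. If two circuits give different final configurations, bisection finds a time at which they agree and after which they disagree. Simulate that one step, using $R$, and discard a circuit that gets it wrong. A correct circuit is never discarded, so eventually all remaining circuits give the right answer. By Lemma~\ref{lem:derand}, $\PSPACE^R=\PP^R$.

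{\em Step 2: Exponential time.} Let $\tau$ be the table of $R$ up to length $p(n)$. An exponential-time computation with such queries can be simulated by a one-tape machine with input $(x,\tau)$. Its tableau is computable from $x$ and the census. By Lemma~\ref{lem:circuit}, the tableau has a circuit with $R$-gates of polynomial size. In $\PSPACE^R$ we can try every circuit of that size, check the first row against $x$ and $R$, check every local transition, and read off the answer. Now apply Step~1.

{\em Step 3: Exponential space.} Let $L$ be decidable in exponential space with such queries. There are $L'\in\PSPACE$ and a polynomial $q$ such that $x\in L$ if and only if $(x,\tau,0^{2^{q(n)}})\in L'$. Run the reduction of Theorem~\ref{thm:tt} on this padded input. This takes time exponential in $n$. Each query is determined by $x$, the census, and its position in the list of queries, so it has complexity at most $\poly(n)$. By (R1), the queries longer than some polynomial in $n$ are nonrandom and need not be asked. Now apply Step~2.
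\end{proof}

\section{One prefix-free machine gives both upper bounds}\label{sec:one}

\begin{thm}\label{thm:one}
There is a universal prefix-free machine $U$ such that the computable sets in $\Ptt^{R_{K_U}}$ are exactly those in $\PSPACE$, and the computable sets in $\NP^{R_{K_U}}$ are exactly those in $\EXPSPACE$.
\end{thm}

In~\cite{AFG}, a machine is built to defeat one given computable set. We defeat all of them at once, using the method of~\cite{CDELM} of charging our losses to the opponent.

\subsection{Games}\label{sec:games}

The following games go back to Muchnik~\cite{MP} and are used in~\cite{AFG,CDELM}. We are given a finite set $Y$ whose elements have positive rational costs, a Boolean function $F$ on its subsets, and a starting position $S\subseteq Y$. The opponent moves first. The players alternately add new elements to the position, possibly none, and play continues forever. We can \emph{force $b$ with $\alpha$ against $\beta$} if we have a strategy that spends at most $\alpha$ and gives the final position the value $b$ whenever the opponent spends at most $\beta$.

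Stopping after two consecutive passes gives a finite game with the same winner, since a winning strategy for the finite game can simply forget each such pair of passes. So the game is determined. Depth-first search finds the winner and a winning move in space polynomial in $|Y|$, the lengths of the numbers involved, and the space needed for $F$. We use two facts.
\begin{enumerate}
\item[(G1)] For every $\gamma\ge0$, we can force some value with $\gamma$ against $\gamma$.
\item[(G2)] Suppose we can force $b$ from $S$ with $\gamma$ against $\gamma$. If $S'\supseteq S$ and $S'\setminus S$ costs at most $\gamma/2$, then we can force $b$ from $S'$ with $\gamma$ against $\gamma/2$.
\end{enumerate}
For (G1), if we cannot force $0$, then the opponent has a strategy forcing $1$. We copy it, feeding it his moves one turn late. For (G2), regard $S'\setminus S$ as part of his first move.

\subsection{Construction}

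Fix a universal prefix-free machine $V$, and set $U(000\sigma)=V(\sigma)$. These descriptions compress the strings in $O=\{y\mid K_V(y)+3<|y|\}$, and $\wt(O)\le1/16$. We enumerate a set $A$ with $\wt(A)\le1/4$. By the KC Theorem, we can then give each $y\in A$ a description of length $|y|-1$ beginning with $1$. Thus $\ov{R_{K_U}}=O\cup A$. Let $S$ denote the current approximation to this set.

Let $\Psi$ range over the tt-reductions with a clock $t(n)$ of the form $n^c+c$ or $2^{n^c+c}$, and let $\varphi$ range over the partial computable functions. Our requirements are
\[
\mathcal R_{\Psi,\varphi}:\quad \Psi^{R_{K_U}}=\varphi\ \Longrightarrow\ \varphi\text{ is computable in space }\poly(t(n)).
\]
We list them in order of priority and start the $i$th strategy at stage $i$. Whenever a strategy is started or restarted, it receives a fresh \emph{floor} $\ell_0\ge20$, larger than all earlier floors and all lengths used so far. Put $\gamma=4^{-\ell_0}$. The \emph{game for $x$} is played on the queries of $\Psi(x)$ longer than $\ell_0$. The string $y$ costs $2^{-|y|}$, and $F$ is the output of $\Psi(x)$ when the position is taken as the set of nonrandom strings. The shorter queries are held fixed.

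\smallskip
{\em Step 1.} Let $S_0=S$. For every $x$, let $v(x)$ be the least value that we can force from $S_0$ in the game for $x$, with $\gamma$ against $\gamma$.

{\em Step 2.} Search for $x$ with $\varphi(x){\downarrow}\ne v(x)$. If meanwhile $\wt(S\setminus S_0)$ exceeds $\gamma/2$, or $S$ changes at a length at most $\ell_0$, return to Step~1.

{\em Step 3.} Restart all strategies of lower priority, with floors above the lengths of the queries of $\Psi(x)$. Then \emph{attack}: using (G2), enumerate strings into $A$ so as to force $v(x)$ with $\gamma$ against $\gamma/2$. If the strings of the game that enter $O$ during the attack come to cost more than $\gamma/2$, call the attack \emph{paid} and return to Step~1. Also return to Step~1 if $S$ changes at a length at most $\ell_0$.

\subsection{Verification}

Attacks in progress at the same time use disjoint sets of strings. Hence paid attacks add weight at most $2\wt(O)\le1/8$ to $A$. Every unpaid attack with floor $\ell_0$, except possibly the last, is ended by a change at a length at most $\ell_0$. So unpaid attacks add weight at most $\sum_{\ell_0\ge20}2^{\ell_0+1}4^{-\ell_0}<1/8$. Thus $\wt(A)\le1/4$.

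Suppose that a strategy is never again restarted. As $\wt(O\cup A)$ is finite, it returns to Step~1 only finitely often. By induction, then, every strategy is restarted only finitely often. If its last attack is never ended, then $\Psi^{R_{K_U}}(x)=v(x)\ne\varphi(x)$. Otherwise it stays in Step~2 forever, and so $\varphi=v$ if $\varphi$ is total. Since $S_0$ is a fixed finite set, $v$ is computable in space $\poly(t(n))$. So every requirement is met.

Every set in $\NP^{R_{K_U}}$ has an exponential-time tt-reduction to $R_{K_U}$. This proves both upper bounds in Theorem~\ref{thm:one}, and Theorems~\ref{thm:tt} and~\ref{thm:T} give the lower bounds. \qed

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The lower bounds are Theorems~\ref{thm:tt} and~\ref{thm:T}. A set in any of the three intersections is computable by Theorem~\ref{thm:cdelm}, so Theorem~\ref{thm:one} gives the upper bounds.
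\end{proof}

\section{Every computable set is efficiently reducible to every $R_{C_U}$}

Call a set $X$ \emph{polynomially approximable} if it has a computable approximation $(X_s)$ such that $X_s\cap\bits^{\le n}$ changes at most $\poly(n)$ times. Computable sets and c.e.\ subsets of $\{1\}^*$ have this property. A routine diagonalization gives c.e.\ sets that do not.

\begin{thm}\label{thm:plain}
The following are equivalent, where $U$ ranges over the universal plain machines.
\begin{enumerate}
\item[(i)] $X$ is polynomially approximable.
\item[(ii)] $X\in\PP^{R_{C_U}}$ for every $U$.
\item[(iii)] For every $U$, there is a tt-reduction from $X$ to $R_{C_U}$ with queries of polynomial length.
\end{enumerate}
\end{thm}

\noindent Clearly (ii) implies (iii). The implication from (iii) to (i) is the analogue of Theorem~\ref{thm:cdelm} for plain complexity. It extends Milovanov's result~\cite{M26} that some $\PP^{R_{C_U}}$ omits the halting problem, although he proves that result for the stronger oracle giving the values of $C_U$.

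\subsection{Coding with short queries}

Kummer~\cite{Kummer} proved that $R_{C_U}$ is tt-complete. We obtain (ii) from (i) by way of a version of his theorem with a bound on the queries.

\begin{prop}\label{prop:kummer}
Let $R=R_{C_U}$, and let $\psi$ be a partial computable function from numbers to strings with $|\psi(j)|\le2^j$. There is an algorithm that, given $j$, decides whether $\psi(j)$ converges and finds its value. It uses space $2^{O(j+1)}$ and queries to $R$ of length $O(j+1)$.
\end{prop}

To deduce (ii), let $\psi(\langle n,i\rangle)$ be the $i$th version of the table of $X_s\cap\bits^{\le n}$. Use a pairing function with $n<\langle n,i\rangle\le\poly(n+i)$. Only polynomially many values of $i$ need to be tried, and the last convergent one gives the correct table. So $X\in\PP^R$ by Theorem~\ref{thm:T}.

The idea of the proof is to write $\psi(j)$ as a message at one length, where it competes with a bounded number of other messages. Which message is ours will be recorded at slightly shorter lengths. As in Kummer's proof, we use the density of $\ov R$ at those lengths as counters. The message for $j-1$ explains how to read these counters. So all messages can be recovered in turn from the first.

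\subsubsection*{Construction}
For each $d\ge1$ we enumerate a set $A_d$. Let $k=2d$ and $Q=2^{3d}$, and let $\mathcal G$ be the set of functions from $\{1,\dots,Q\}$ to itself. Our messages for $j$ will be triples $(G,v,z)$. Here $G\subseteq\mathcal G$, $v$ is $\uparrow$ or a string of length at most $2^j$, and $0\le z\le Q$. Compute from $d$ a number $E>|\mathcal G|+3k$ so large that these triples are messages for the parameters $k$ and $e_j=E(j+1)$. \emph{Block $j$} consists of the length $\ell_j=2e_j+k$ and the next $|\mathcal G|$ lengths, which we name $\ell_{j,g}$ for $g\in\mathcal G$. The blocks are disjoint.

Let $S$ be the current approximation to $\ov R\cup A_d$. Let $\Lambda_j$ be the lexicographically ordered list of messages written in $S\cap\bits^{\ell_j}$. The \emph{counter} of $g$ in block $j$ is
\[
c_j(g)=\lfloor2^d\mu_{\ell_{j,g}}(S)\rfloor\in\{0,\dots,2^d\}.
\]
Each block keeps a current message $w_j$ and a set $G_j$, initially $\mathcal G$. At stage $s$ we take one step in the enumeration of $\ov R$, and then do the following for $j=s,s-1,\dots,0$.

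\smallskip
{\em Step 1.} If $j<s$, let $i$ be the position of $w_{j+1}$ in $\Lambda_{j+1}$. Remove from $G_j$ each $g$ with $g(|\Lambda_{j+1}|)\ne i$. Raise the counter of each removed $g$ by one, by enumerating into $A_d$ exactly $2^{\ell_{j,g}-d}$ strings of length $\ell_{j,g}$ that are not in $S$.

{\em Step 2.} Let $m_j=\min\{c_j(g)\mid g\in G_j\}$. Suppose that $j=s$, or that $m_j$ or $\psi(j)[s]$ has changed since the previous stage. Then choose $z$ such that $(G_j,\psi(j)[s],z)\notin\Lambda_j$. Make this triple the new $w_j$, and enumerate its footprint into $A_d$.

\smallskip
If some instruction cannot be carried out, the construction for $d$ stops.

\subsubsection*{Verification}
Each $g$ is removed from $G_j$ at most once. The number $m_j$ never decreases, so $w_j$ is chosen at most $2^d+2$ times. Hence $\sup_\ell\mu_\ell(A_d)=O(2^{-d})$. Fix a large $d$. By Lemma~\ref{lem:compress} we always have $S\subseteq\ov R$, and $S$ converges to $\ov R$.

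The construction for this $d$ never stops. By (R2) there are enough strings for Step~1. By Lemma~\ref{lem:hash}(a) we have $|\Lambda_j|\le Q$, so $z$ can be chosen. Finally, $\Lambda_{j+1}$ grows whenever $w_{j+1}$ changes. So Step~1 never prescribes two different values at the same argument, and $G_j$ stays nonempty.

Everything in a given block eventually settles, and from now on we refer to final values. Let $w_j=(G,v,z)$, so that $v=\psi(j)$. When $w_j$ was chosen, $m_j$ already had its final value, and every $g\in G$ had counter at least $m_j$. Any $g\in G$ removed later therefore has final counter greater than $m_j$. Some member of $G_j\subseteq G$ has final counter exactly $m_j$. So every $g\in G$ with least final counter belongs to $G_j$. For such a $g$,
\[
w_{j+1}\text{ is the entry of $\Lambda_{j+1}$ in position }g(|\Lambda_{j+1}|).
\]
The counters and lists are computable from $R$ by exhaustive search. Starting from the constant $w_0$, we thus find $w_1,\dots,w_j$ within the stated bounds. This proves Proposition~\ref{prop:kummer}. \qed

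\begin{cor}\label{cor:plain}
The class $\bigcap_U\PP^{R_{C_U}}$ contains every computable set. The class $\bigcap_U\Ptt^{R_{C_U}}$ contains a computable set outside $\EXPSPACE$.
\end{cor}

\begin{proof}
The first claim is a case of (i)$\Rightarrow$(ii). For the second, let $B\subseteq\omega$ be computable but not elementary. Let $X=\{1^{t(j)}\mid j\in B\}$, where $t(j)=2^{2^{2^j}}$. Then $X\notin\EXPSPACE$. In time $\poly(t(j))$ we can query all strings of length $O(j+1)$ and run the algorithm of Proposition~\ref{prop:kummer} for the characteristic function of $B$.
\end{proof}

\subsection{Avoiding all other sets}

It remains to show that (iii) implies (i). Let $X$ not be polynomially approximable. We may assume that it has a computable approximation $(X_s)$, since otherwise (iii) fails for every $U$. We build two machines $U_0,U_1$, with sets of random strings $R_0,R_1$, so that (iii) fails for one of them.

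As in~\cite{CDELM}, we try to force a disagreement between the machines, using a stack of games with decreasing budgets. The new difficulty is that there is a separate supply of descriptions at each length. We might spend at one length while the opponent spends at another, so his spending no longer pays for ours directly. We handle this by multiplicative weights: a length becomes expensive when we have outspent him there. Prices of a different kind are used in~\cite{M26}.

\subsubsection*{Construction}
Fix a universal plain machine $V$, and let $U_j(0^{12}\sigma)=V(\sigma)$. These descriptions compress the set $O=\{y\mid C_V(y)+12<|y|\}$, and $\mu_\ell(O)<2^{-12}$. We enumerate sets $A_0,A_1$ with $\mu_\ell(A_j)\le1/4$ for all $\ell$. There are then enough strings of length $\ell-1$ beginning with $1$ to describe $A_j\cap\bits^\ell$. So we can arrange that $\ov{R_j}=O\cup A_j$.

At each moment, using the current approximations, put
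\[
u_\ell=\mu_\ell(A_0)+\mu_\ell(A_1)-512\mu_\ell(O),\qquad
\phi_\ell(u)=\ell^{24u-2},\qquad
\Phi=\sum_{\ell\ge2}\phi_\ell(u_\ell).
\]
The current \emph{price} $\pi_\ell$ is a rational number, computed from $\ell$ and $u_\ell$, between $\phi_\ell'(u_\ell)/2$ and $\phi_\ell'(u_\ell)$. A string of length $\ell$ costs $\pi_\ell2^{-\ell}$.

Let $\Psi_0,\Psi_1$ be partial tt-reductions whose query lengths are bounded by a given increasing polynomial $p\ge1$. For each such pair we have the requirement that $\Psi_0^{R_0}$ and $\Psi_1^{R_1}$ are not both equal to $X$. Strategies are started and receive floors $\ell_0\ge20$ as in Section~\ref{sec:one}. Put
\[
m(n)=\ell_0+p(n),\qquad\gamma_n=4^{-\ell_0}m(n)^{-6}.
\]
\emph{Game $j$ for $x$} is played on the strings with lengths in $(\ell_0,m(|x|)]$. It starts from the current $O\cup A_j$, and its value is the output of $\Psi_j(x)$. An attack on $x$ is \emph{available} if, for some bit $b$ and some $\gamma=2^{-i}\gamma_{|x|}$ with $i\ge0$, we can force $b$ in game $0$ and $1-b$ in game $1$, each with $32\gamma$ against $\gamma$ at the current prices. This is decidable, since for large $i$ neither player can afford a move.

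A strategy works in rounds $n=0,1,\dots$. On entering round $n$, it restarts all strategies of lower priority with floors above $m(n)$. It waits until both truth tables are defined for all inputs of length at most $n$. After that, it does the following at each stage $s$ at which it is not already attacking.

\smallskip
{\em Case 1: An attack is available on some $x$ with $|x|\le n$.} Begin to play both games, keeping the current prices for the duration of the attack. If the strings of these games that enter $O$ during the attack come to cost more than $\gamma$, end the attack and call it \emph{paid}. Also end it if $R_0$ or $R_1$ changes at a length at most $\ell_0$.

{\em Case 2: Otherwise.} If the current outputs of both reductions agree with $X_s$ on $\bits^{\le n}$, let $s_n=s$ and enter round $n+1$ at the next stage.

\subsubsection*{Verification}
Attacks in progress at the same time use disjoint intervals of lengths. We also note that
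\begin{equation}\label{eq:slow}
\parbox{0.85\textwidth}{if $2\le\ell\le m$ and $u$ moves by at most $1/(24m)$, then $\phi'_\ell(u)$ changes by a factor of at most $\ell^{1/m}\le2$.}
\end{equation}

\begin{lem}\label{lem:potential}
At every moment $\Phi<2$. Consequently $\mu_\ell(A_j)\le1/4$ and $\ell^{-5}\le\pi_\ell\le24\ell^2$ for all $\ell\ge2$.
\end{lem}

\begin{proof}
Always $u_\ell\ge-1/8$, and $\Phi<2$ implies $u_\ell<1/8$. This gives the consequences. Initially $\Phi<1$. Arguing by induction on time, we may assume that the bounds on prices held at the start of every attack so far. Charge each change in $\phi_\ell(u_\ell)$ to the attack then using length $\ell$, if there is one. Uncharged changes come from $O$ and only lower $\Phi$.

Consider an attack with parameter $\gamma$ on the lengths in $(\ell_0,m]$. Let $u_\ell$ and $\pi_\ell$ have their values at its start. Let $a_\ell$ be the total density that it has added to $A_0$ and $A_1$ at length $\ell$, so that $\sum\pi_\ell a_\ell\le64\gamma$. If the attack has been paid, choose $v_\ell\ge0$, at most the density added to $O$ at length $\ell$ during the attack, with $\sum\pi_\ell v_\ell=\gamma$. Otherwise let $v_\ell=0$. Both $a_\ell$ and $512v_\ell$ are at most $512\gamma m^5<1/(24m)$. Since $\phi_\ell$ is increasing, \eqref{eq:slow} shows that the charge to the attack is at most
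\[
\sum_\ell\bigl(\phi_\ell(u_\ell+a_\ell-512v_\ell)-\phi_\ell(u_\ell)\bigr)
\le\sum_\ell(4\pi_\ell a_\ell-256\pi_\ell v_\ell).
\]
This is at most $0$ for a paid attack, and at most $256\gamma$ for any other. At most $2^{\ell_0+2}$ attacks with floor $\ell_0$ are unpaid, counting one in progress. So the total charge is at most $\sum_{\ell_0\ge20}2^{\ell_0+10}4^{-\ell_0}<1$.
\end{proof}

\begin{lem}\label{lem:stable}
Fix a strategy with floor $\ell_0$. Let $|x|=n$ and $m=m(n)$. Suppose that at stages $s<t$ both truth tables for $x$ are defined and no attack on $x$ is available. Suppose also that, between these stages, $R_0$ and $R_1$ do not change at lengths at most $\ell_0$, and the total weight added to $O$, $A_0$ and $A_1$ at lengths in $(\ell_0,m]$ is at most $\zeta_n=\gamma_n/(48m^2)$. Then the outputs of both reductions on $x$ at both stages are all equal.
\end{lem}

\begin{proof}
Consider either stage. By (G1), choose a value $b^j_i$ that we can force in game $j$ with $2^{-i}\gamma_n$ against $2^{-i}\gamma_n$. As no attack is available, $b^0_i=b^1_i$ and $b^0_i=b^1_{i+1}$ for all $i$. For large $i$, the value $b^j_i$ is the current output of $\Psi_j(x)$. So the two outputs agree, and we can force their common value in either game with $\gamma_n$ against $\gamma_n$.

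Let $b$ and $b'$ be the common outputs at stages $s$ and $t$. At the prices of stage $s$, the change in game $0$ costs at most $24m^2\zeta_n=\gamma_n/2$. By (G2), at stage $t$ we can still force $b$ in game $0$ with $\gamma_n$ against $\gamma_n/2$ at those prices. Each $u_\ell$ in the game has moved by at most $512\zeta_n<1/(24m)$. By~\eqref{eq:slow}, each price has changed by a factor of at most $4$. So at the new prices we can force $b$ in game $0$ with $4\gamma_n$ against $\gamma_n/8$. We can also force $b'$ in game $1$ with these budgets. As no attack with $\gamma=\gamma_n/8$ is available, $b=b'$.
\end{proof}

\begin{lem}
Each strategy enters only finitely many rounds, and its requirement is met.
\end{lem}

\begin{proof}
By induction, consider the strategy after its last restart. Suppose it completes every round. Then $(X_{s_i})_{i\in\omega}$ is a computable approximation to $X$. Let $i\ge n$, and suppose that $X_{s_i}$ and $X_{s_{i+1}}$ differ on $\bits^{\le n}$. By Lemma~\ref{lem:stable}, between these stages either $R_0$ or $R_1$ changed at a length at most $\ell_0$, or weight more than $\zeta_n$ was added to $O$, $A_0$ and $A_1$ at lengths in $(\ell_0,m(n)]$. So this approximation changes on $\bits^{\le n}$ at most
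\[
n+2^{\ell_0+2}+3m(n)/\zeta_n=\poly(n)
\]
times. This contradicts the choice of $X$.

Hence there is a last round $n$. If some truth table is never defined, the requirement is met. Otherwise, only finitely many attacks are ended in this round, since each ending needs a new enumeration at a length at most $m(n)$. If the last attack is never ended, then $\Psi_0^{R_0}\ne\Psi_1^{R_1}$. In the remaining case, Case~2 applies at almost every stage without ending the round. Then one of the two reductions differs from $X$ on $\bits^{\le n}$.
\end{proof}

So (iii) fails for $U_0$ or for $U_1$, and Theorem~\ref{thm:plain} is proved. \qed

\medskip
One of the four deterministic polynomial-time classes remains undetermined. By Theorem~\ref{thm:tt} and Corollary~\ref{cor:plain}, it properly contains PSPACE.

\begin{qu}
Which sets belong to $\bigcap_U\Ptt^{R_{C_U}}$?
\end{qu}

\end{document}
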